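# Effective dynamics of the quantum Townes soliton in the two-dimensional delta-Bose gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the large-$N$ dynamics of the bound state of $N$ bosons in the plane with zero-range attraction. The scattering length and an external potential may depend on time. We prove that, for times of order $\sqrt N/|E_N|$, the gas remains a Townes soliton whose centre and radius obey Newton's equations in an explicit logarithmic potential. This potential is a quantum effect and is absent from the cubic Schrödinger equation. The result establishes the breathing dynamics predicted by Petrov at every fixed amplitude, including the frequency $3.80\,|E_N|/\sqrt N$ of small oscillations. The proof combines the exact scaling law of the Hamiltonian with a two-sided estimate on the contact.

*AMS 2020 classification:* 81V73, 35Q55, 81Q10.

*Keywords:* delta-Bose gas; Townes soliton; quantum anomaly; effective dynamics; critical 2d stochastic heat flow.

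## 1. Introduction

The two-dimensional delta-Bose gas is a system of $N$ particles with an attraction of zero range, obtained by renormalization. Fix a smooth radial probability density $\omega$ supported in the disc of radius $1/2$. Put $\omega_b=b^{-2}\omega(\cdot/b)$ and $v_b=\omega_b*\omega_b$, and consider on $L^2(\mathbb R^{2N})$

$$H^\theta_{N,\varepsilon}=-\frac12\sum_i\Delta_i-\beta_\varepsilon^2\sum_{i<j}v_\varepsilon(x_i-x_j),\qquad \frac{2\pi}{\beta_\varepsilon^2}=\log\frac1\varepsilon-\frac\theta2+c_\omega. \tag{1.1}$$

As $\varepsilon\to0$, these operators converge in the norm resolvent sense [GH] to the Hamiltonian $H^\theta_N$ of [DFT]; see also [DR, GQT]. The constant $c_\omega$ is chosen so that the two-body energy is $-e^\theta$. The semigroup of $H_N^\theta$ gives the $N$-th moment of the critical 2d stochastic heat flow [GQT, CSZ].

Let $E^\theta_N$ be the bottom of the spectrum, which is unchanged by restriction to bosons. Li and Wang [LW], using [GN] for one of the two bounds, showed that $\log|E_N^\theta|$ lies between $cN$ and $CN\log N$. Frank and Seiringer [FS] then proved the prediction of Rajeev [Ra] and of Hammer and Son [HS]:

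$$\log|E_N^\theta|=\theta+\kappa N+o(N),\qquad \kappa=4\pi C_{\rm GN}\approx2.148. \tag{1.2}$$

Here $C_{\rm GN}$ is the best constant in $\|u\|_4^4\le C_{\rm GN}\|u\|_2^2\|\nabla u\|_2^2$.

Behind (1.2) lies the picture of a droplet shaped like the Townes soliton of the mass-critical cubic Schrödinger equation. That equation is scale invariant. Its solitons have every size and zero energy, and arbitrarily small perturbations make them collapse or disperse. Renormalization breaks the scale invariance, an effect known as the quantum anomaly [OPL]. The resulting correction is smaller than the kinetic energy by a factor $N$, yet it is expected to fix the size of the droplet and to govern its motion. Petrov [Pe] proposed an equation for this motion, using Bogoliubov theory and a Born–Oppenheimer approximation.

We derive Petrov's equation, together with its extension to driven systems, from the $N$-body Schrödinger equation.

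## 2. Main results

Section 2.1 presents the effective dynamics. Section 2.2 states the two static results on which it rests.

### 2.1. Part I: Motion of the droplet

Let $Q$ be the positive radial $H^1$ solution of $\Delta Q-Q+Q^3=0$, and set

$$\rho=Q^2/\|Q\|_2^2,\qquad \rho_{r,p}=r^{-2}\rho\big((\cdot-p)/r\big),\qquad m=\int|y|^2\rho(y)\,dy\approx1.187.$$

We choose the unit of length by taking $\theta=\theta_N$, where

$$E_N^{\theta_N}=-\mathfrak e,\qquad \mathfrak e:=\frac1{2\kappa}.$$

By (1.2), $\theta_N=-\kappa N+o(N)$. Let $h$ be the quadratic form of $H_N^{\theta_N}$, and let $\mathcal E=h+\mathfrak e\ge0$ be the excitation energy.

A configuration $x$ has empirical measure $\mu=N^{-1}\sum_i\delta_{x_i}$ and barycentre $\bar x$. Probabilities in a state $\psi$ refer to $|\psi|^2dx$, and $\langle F\rangle_\psi=\int F|\psi|^2$. We write $W_2$ for the quadratic Wasserstein distance and $D=W_2(\mu,\rho)$.

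**Definition 2.1.** A *droplet* is a sequence of normalized bosonic states $\psi_N$ such that $\mathcal E[\psi_N]\to0$ and $\bar x\to0$ in probability.

Droplets exist: multiply any approximate ground state of the relative motion by a Gaussian in $\bar x$ of width $N^{-1/4}$.

Let $s(\tau)$ be real and smooth. Let $V(\tau,y)$ be real, smooth and bounded, with bounded derivatives. We study

$$i\partial_t\Psi_N=\Big(H_N^{\theta_N+s(\tau)}+\frac1N\sum_iV(\tau,x_i)\Big)\Psi_N,\qquad \tau=\frac t{\sqrt N}. \tag{2.1}$$

Both perturbations are of the order of the total binding energy. The effective potential is

$$\mathcal U(\tau,R,q)=-\frac{\mathfrak e}{R^2}\big(1+s(\tau)+2\log R\big)+\int V(\tau,y)\rho_{R,q}(y)\,dy,$$

and the effective equations, in the time $\tau$, are

$$q''=-\nabla_q\,\mathcal U,\qquad mR''=-\partial_R\,\mathcal U. \tag{2.2}$$

Their solutions are global and satisfy $R>0$, because $\mathcal U\to+\infty$ as $R\to0$ and $|\partial_\tau\mathcal U|\le \mathcal U+C$ locally in time. With a solution we associate the unitary operator

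$$\big(L_N(\tau)\Phi\big)(x)=\frac{e^{iS(x)}}{R^{N}}\,\Phi\Big(\frac{x_1-q}R,\dots,\frac{x_N-q}R\Big),$$

$$S(x)=\frac1{\sqrt N}\sum_i\Big(q'\cdot(x_i-q)+\frac{R'}{2R}|x_i-q|^2\Big).$$

**Theorem 2.2.** *Let $(R,q)$ be any solution of (2.2) and let $(\psi_N)$ be a droplet. Let $\Psi_N$ solve (2.1) with $\Psi_N(0)=L_N(0)\psi_N$. There are normalized bosonic states $\Phi_N(\tau)$ such that, for every $\tau_0>0$,*

$$\sup_{0\le\tau\le\tau_0}\Big(\big\|\Psi_N(\sqrt N\tau)-L_N(\tau)\Phi_N(\tau)\big\|+\mathcal E[\Phi_N(\tau)]+\langle D^2\rangle_{\Phi_N(\tau)}\Big)\longrightarrow0. \tag{2.3}$$

*Moreover, in the state $\Psi_N(\sqrt N\tau)$ and uniformly for $\tau\le\tau_0$:*

1. *$W_2(\mu,\rho_{R(\tau),q(\tau)})\to0$ in probability;*
2. *the one-particle density matrix converges in trace norm to the projection onto $\sqrt{\rho_{R(\tau),q(\tau)}}$.*

Thus an observer who follows the classical trajectory sees an approximate ground state at all these times. The simplest case is a sudden change of the scattering length.

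**Corollary 2.3.** *Let $s$ be constant, $V=0$ and $\Psi_N(0)=\psi_N$. The limiting radius solves*

$$\kappa m\,R''=-\frac{s+2\log R}{R^3},\qquad R(0)=1,\quad R'(0)=0.$$

*If $s>-1$ and $s\ne0$, it oscillates periodically. If $s\le-1$, it tends to infinity. As $s\to0$, the angular frequency of the limiting motion, expressed in the original time, tends to*

$$\sqrt{\frac{8\kappa}m}\;\frac{|E_N|}{\sqrt N}\approx3.80\,\frac{|E_N|}{\sqrt N}.$$

Indeed, the conserved energy is $-\mathfrak e(1+s)$. The potential $\mathcal U$ has a single critical point and tends to $0$ from below at infinity. Finally, $\partial_R^2\,\mathcal U=4\mathfrak e$ at $R=1$, $s=0$.

For $s=0$ and $V=0$, the radial equation in (2.2) is the one given by the action [Pe, (25)]. The frequency is [Pe, (26)], which was also obtained from a modified Gross–Pitaevskii equation in [SBHTV]. Petrov notes that large oscillations have enough energy to emit particles. Theorem 2.2 shows that no damping is visible on the time scale $\sqrt N$, at any fixed amplitude.

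Earlier derivations of focusing dynamics in the plane [CH, JP, BDN, Re] concern rescaled regular potentials and lead to the cubic equation on times of order one. Error bounds with slow growth in time are known in other mean-field settings; see [BBM]. Here the interaction has zero range, the time is of order $\sqrt N$, and the mean-field soliton is unstable. To our knowledge, no effective dynamics had been derived in this regime. Our proof gives no rate of convergence, and it does not determine the fluctuations of the radius around $R(\tau)$.

### 2.2. Part II: Low-energy states

The dynamics requires information at the precision $o(|E_N|)$, which (1.2) does not provide.

**Theorem 2.4.** *If $\psi_N$ is normalized and $\mathcal E[\psi_N]\to0$, then $W_2(\mu,\rho_{1,\bar x})\to0$ in probability. The one-particle density matrix of a droplet converges in trace norm to the projection onto $\sqrt\rho$.*

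The *contact* $\mathcal C$ is minus the derivative of the quadratic form in $\theta$; see (3.1). Let $\mathsf d$ be the bounded-Lipschitz distance between probability measures. We say that a form inequality holds *on* a closed set if it holds for all states supported in that set.

**Proposition 2.5.** *For all $K>1$ and $\xi>0$ there is $\eta>0$ such that, for large $N$ and all $r\in[1/K,K]$,*

$$\pm\big(\mathcal C-\mathfrak e r^{-2}\big)\le\xi\,(1+\mathcal E)\qquad\text{on }\big\{\inf\nolimits_p\mathsf d(\mu,\rho_{r,p})\le\eta\big\}.$$

The contact is therefore a function of the visible radius. This identifies the anomalous force without a Bogoliubov computation.

### 2.3. Outline and notation

Section 3 collects preliminaries. Section 4 proves Theorem 2.2 from Theorem 2.4 and a form estimate, Proposition 4.2. Sections 5 and 6 establish a mean-field lower bound and Proposition 2.5. Section 7 proves Theorem 2.4, and Section 8 proves Proposition 4.2.

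| Symbol | Description |
|---|---|
| $\mu_b$ | $\omega_b*\mu$ |
| $\mathcal M$ | the family of all $\rho_{r,p}$ |
| $\varrho_{ijl}^2$ | the sum of the squared sides of the triangle $x_ix_jx_l$ |
| $\ell_\delta$ | the concentration length (3.3) |
| $\mathcal D$, $\mathcal Q$ | the form domain, and its subspace where $\lvert x\rvert\psi\in L^2$ |

## 3. Preliminaries

### 3.1. The quadratic form

We work on all of $L^2(\mathbb R^{2N})$. The form $h^\theta$ of $H_N^\theta$ is described explicitly in [DFT, GH]; see also [FS, Section 2]. It is closed, bounded below and translation invariant, and its domain $\mathcal D$ does not depend on $\theta$. There is a form $\mathcal C\ge0$ on $\mathcal D$ such that

$$h^{\theta+s}=h^\theta-s\,\mathcal C,\qquad h^\theta\big[R^{-N}\psi(\cdot/R)\big]=R^{-2}h^{\theta+2\log R}[\psi]. \tag{3.1}$$

In particular,

$$h-s\,\mathcal C\ge-\mathfrak e\,e^{s}\qquad(s\in\mathbb R). \tag{3.2}$$

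For fixed $N$ and $\theta$, the forms $h_\varepsilon$ of (1.1) are uniformly bounded below, and their spectral bottoms converge. Resolvent convergence also gives Mosco convergence [Mo]. Thus $h^\theta[\psi]\le\liminf h_\varepsilon[\psi_\varepsilon]$ whenever $\psi_\varepsilon\to\psi$ in $L^2$. Every $\psi\in\mathcal D$ has a *recovery sequence*, along which $h_\varepsilon[\psi_\varepsilon]\to h^\theta[\psi]$.

**Lemma 3.1.** *Let $\chi_k$ be countably many real Lipschitz functions with $\sum\chi_k^2=1$ and $\sum|\nabla\chi_k|^2$ bounded. Then*

$$h^\theta[\psi]\ge\sum_kh^\theta[\chi_k\psi]-\frac12\Big\langle\sum_k|\nabla\chi_k|^2\Big\rangle_\psi.$$

*Moreover, $\psi$ has a recovery sequence supported within any prescribed positive distance of $\operatorname{supp}\psi$.*

*Proof.* For $h_\varepsilon$ the inequality is the IMS identity. Apply it to a recovery sequence and use Fatou's lemma. For the second claim, take two functions $\chi_1,\chi_2$ with $\chi_1=1$ near $\operatorname{supp}\psi$. The error term and $\|\chi_2\psi_\varepsilon\|$ tend to zero, so $\chi_1\psi_\varepsilon$ is again a recovery sequence. ∎

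The next lemma is proved in Section 5.3.

**Lemma 3.2.** *Fix $N$ and $\theta$.*

1. *If $\psi\in\mathcal D$, then $\psi/\varrho_{ijl}\in L^2$.*
2. *Let $S$ be real, smooth and permutation symmetric, with bounded Hessian. Then $(1+|x|)^{-1}\nabla S\cdot\nabla$ is bounded from $\mathcal D$ to $L^2$, and for $\psi\in\mathcal Q$,*
$$h^\theta[e^{iS}\psi]=h^\theta[\psi]+\operatorname{Im}\int\bar\psi\,\nabla S\cdot\nabla\psi+\tfrac12\langle|\nabla S|^2\rangle_\psi.$$

### 3.2. Collective variables

For $0<\delta<1/4$ and $n=\lceil\delta N\rceil$, define

$$\ell_\delta^2=\min_{|I|=n}\ \min_{y\in\mathbb R^2}\ \frac1n\sum_{i\in I}|x_i-y|^2. \tag{3.3}$$

This is the minimum of the distance-to-measure function of [CCM]. It is nondecreasing in $\delta$. Every disc of radius less than $\ell_\delta$ contains at most $\delta N$ particles, and some disc of radius $2\ell_\delta$ contains at least $\delta N/2$.

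The functions $\ell_\delta$, $D$ and $\mathsf d(\mu,\nu)$, and infima of the last over $\nu$, have Lipschitz constants $O(N^{-1/2})$ on $\mathbb R^{2N}$. A partition of unity built from them, with margins and overlap numbers independent of $N$, therefore has error $O(1/N)$ in Lemma 3.1. We call such a partition *collective*.

### 3.3. The Townes profile

The function $Q$ is Schwartz, and $\nabla\log Q$ is bounded and Lipschitz. We have $\|\nabla\sqrt\rho\|_2=1$ and $\int\rho^2=C_{\rm GN}$.

We use the following compactness property [We, Kw, Li]. Suppose that $u_k\ge0$, $\|u_k\|_2\le1$, $\|\nabla u_k\|_2=1$ and $\|u_k\|_4^4\to C_{\rm GN}$. Then suitable translates of $u_k$ converge to $\sqrt\rho$ in $H^1$.

## 4. Proof ideas and derivation of the effective dynamics

We pass to the frame in which the classical trajectory is at rest, using the lens transformation [Ni, PR]. In that frame, $H_N^{\theta_N}$ is perturbed by a term of order one for a time of order $\sqrt N$. Equations (2.2) say exactly that this perturbation is flat along $\mathcal M$ at $\rho$. We then use a modulated energy argument, in the spirit of the work on stable solitons in [BJ, FGJS].

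### 4.1. The comoving frame

For a number $a$ and a function $W$ on $\mathbb R^2$, define a form and its classical counterpart:

$$\mathcal B=-a(\mathcal C-\mathfrak e)+\int W\,d(\mu-\rho),\qquad B(r,p)=-\frac{a\mathfrak e}{r^2}+\int W\rho_{r,p}.$$

Let $\mathcal B_\tau$ correspond to

$$a=s+2\log R,\qquad W(y)=R^2\Big(V(\tau,q+Ry)+R\,q''\cdot y+\tfrac12RR''|y|^2\Big), \tag{4.1}$$

and let $\mathcal B_\tau'$ correspond to $(\partial_\tau a,\partial_\tau W)$. For the pair (4.1),

$$\nabla_pB(1,0)=R^3(q''+\nabla_q\,\mathcal U),\qquad \partial_rB(1,0)=R^3(mR''+\partial_R\,\mathcal U).$$

Hence (2.2) is equivalent to $\nabla B(1,0)=0$. This condition is linear in $(a,W)$, so it also holds for the differentiated pair.

**Lemma 4.1.** *Let $\Psi$ solve (2.1) with normalized $\Psi(0)\in\mathcal Q$, and put $\Phi(\tau)=L_N(\tau)^{-1}\Psi(\sqrt N\tau)$. For $\tau\le\tau_0$,*

$$(\mathcal E+\mathcal B_\tau)[\Phi(\tau)]=(\mathcal E+\mathcal B_0)[\Phi(0)]+\int_0^\tau\mathcal B'_\sigma[\Phi(\sigma)]\,d\sigma, \tag{4.2}$$

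$$\langle D^2\rangle_{\Phi(\tau)}\le\langle D^2\rangle_{\Phi(0)}+C\int_0^\tau\Big(\mathcal E[\Phi(\sigma)]+\langle D^2\rangle_{\Phi(\sigma)}\Big)d\sigma, \tag{4.3}$$

*with $C$ independent of $N$.*

*Proof.* **Step 1.** The forms in (2.1) are closed on the fixed domain $\mathcal D$ and are smooth in time. By Kisyński's theorem [Ki], they generate a unitary propagator, and $\Psi\in C(\mathcal D)\cap C^1(\mathcal D^*)$.

Let $F$ be real, smooth, symmetric and compactly supported. Differentiating Lemma 3.2(2) with $S=\lambda F$ at $\lambda=0$ gives

$$\frac d{dt}\langle F\rangle_\Psi=\operatorname{Im}\int\bar\Psi\,\nabla F\cdot\nabla\Psi.$$

Since $\mathcal E[e^{i\lambda F}\Psi]\ge0$ for all real $\lambda$, the same lemma yields

$$\Big|\frac d{dt}\langle F\rangle_\Psi\Big|^2\le2\,\mathcal E[\Psi]\,\langle|\nabla F|^2\rangle_\Psi. \tag{4.4}$$

Applying this to truncations of $|x|^2$ shows that $\langle|x|^2\rangle_\Psi$ is finite and continuous. Thus $\Psi\in C(\mathcal Q)$.

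**Step 2.** By (3.1) and Lemma 3.2(2), $L_N$ is strongly continuous on $\mathcal Q$ and strongly $C^1$ from $\mathcal Q$ to $\mathcal Q^*$. The generator of its translation and dilation is $-\nabla S\cdot\nabla-\frac12\Delta S$. In the equation for $\Phi$, this cancels the first-order term of Lemma 3.2(2). Furthermore,

$$\partial_tS+\tfrac12|\nabla S|^2=\frac1N\sum_i\Big(q''\cdot(x_i-q)+\frac{R''}{2R}|x_i-q|^2\Big)-\tfrac12|q'|^2.$$

Using (3.1), we conclude that, up to a scalar phase,

$$i\partial_\tau\Phi=\sqrt N\,R^{-2}\,\mathcal K_\tau\Phi\quad\text{in }\mathcal Q^*,\qquad \mathcal K_\tau=\mathcal E+\mathcal B_\tau.$$

**Step 3.** Remove the prefactor by a change of time, and let a superscript $\lambda$ denote mollification in time at scale $\lambda$. The equation gives $\operatorname{Re}\langle\partial\Phi^\lambda,(\mathcal K\Phi)^\lambda\rangle=0$. We also have

$$\|\partial\Phi^\lambda\|_{\mathcal Q}=o(1/\lambda),\qquad \|(\mathcal K\Phi)^\lambda-\mathcal K\Phi^\lambda\|_{\mathcal Q^*}=O(\lambda).$$

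Hence $\partial(\mathcal K[\Phi^\lambda])=(\partial\mathcal K)[\Phi^\lambda]+o(1)$, which proves (4.2).

The argument for (4.4) also applies to $\Phi$ in the changed time. Its integrated form extends to $F=D^2$ by mollification and truncation. Since $|\nabla D^2|^2\le4D^2/N$, the factors $\sqrt N$ cancel, and (4.3) follows. ∎

### 4.2. Flatness and completion of the proof

The key estimate transfers the flatness of $B$ to the form $\mathcal B$.

**Proposition 4.2.** *Let $a(\tau)$ and $W(\tau,y)$ be continuous for $\tau\in[0,\tau_0]$, with $|W|\le A(1+|y|^2)$. Assume that $\nabla B(1,0)=0$ for every $\tau$. Then, as forms on $\mathcal Q$ and uniformly in $\tau$,*

$$\pm\mathcal B\le\tfrac12\mathcal E+CD^2+o(1)\qquad(N\to\infty).$$

*Proof of Theorem 2.2.* By Theorem 2.4, $D\to0$ in probability in the state $\psi_N$. Localize $\psi_N$ to $\{D\le1\}$ by a collective partition and normalize. We obtain bosonic states $\Phi_N(0)\in\mathcal Q$ with

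$$\|\Phi_N(0)-\psi_N\|+\mathcal E[\Phi_N(0)]+\langle D^2\rangle_{\Phi_N(0)}\to0.$$

Evolve $L_N(0)\Phi_N(0)$ by (2.1), and define $\Phi_N(\tau)$ as in Lemma 4.1. The first term of (2.3) is then constant in time, by unitarity.

Put $y_N(\tau)=\mathcal E[\Phi_N(\tau)]+\langle D^2\rangle_{\Phi_N(\tau)}$. Proposition 4.2 applies to both $\mathcal B_\tau$ and $\mathcal B'_\tau$. Inserting it into (4.2) and using (4.3), we obtain

$$y_N(\tau)\le Cy_N(0)+o(1)+C\int_0^\tau y_N.$$

Gronwall's lemma proves (2.3), and assertion 1 follows.

For any sequence $\tau_N\le\tau_0$, the states $\Phi_N(\tau_N)$ form a droplet. The operator $L_N$ is the tensor power of a one-particle unitary whose phase tends to zero locally uniformly. Assertion 2 therefore follows from Theorem 2.4. ∎

## 5. The Jastrow representation

Constants in this section depend only on $\omega$. The parameters $N$, $\theta$ and $b$ are fixed as $\varepsilon\to0$.

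### 5.1. Removing the two-body singularity

Let $\zeta$ be the regular radial solution of $-\Delta\zeta=\beta_\varepsilon^2v_\varepsilon\zeta$, normalized to equal $\log(a_\varepsilon/|z|)$ for $|z|\ge\varepsilon$. Since $\beta_\varepsilon$ is small, $\zeta=\zeta(0)(1+O(\beta_\varepsilon^2))$ for $|z|\le\varepsilon$. The normalization gives $\beta_\varepsilon^2\int v_\varepsilon\zeta=2\pi$, so $\zeta=2\pi/\beta_\varepsilon^2+O(1)$ there. Hence $\log a_\varepsilon=-\theta/2+O(1)$.

Put $w=v_b*\log|\cdot|$ and $\sigma=w-\log|\cdot|$. Newton's theorem gives $0\le\sigma(z)\le\log_+(b/|z|)$. Define

$$f=\gamma\big(\zeta+w-w(0)\big),\qquad \frac1\gamma=\log a_\varepsilon-w(0)=-\frac\theta2-\log b+O(1). \tag{5.1}$$

We assume that $0<\gamma\le1$. Then $1\le f\le1+\gamma\sigma$. Since $w-w(0)=O(\varepsilon^2/b^2)$ on the support of $v_\varepsilon$,

$$(-\Delta-\beta_\varepsilon^2v_\varepsilon)f=-2\pi\gamma v_b+o_\varepsilon(1)$$

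uniformly. The odd vector field $F=\nabla\log f$ satisfies

$$|z||F(z)|+|z|^2|\nabla F(z)|\le C\gamma\,1_{\{|z|\le b\}}. \tag{5.2}$$

We use an elementary fact several times. If $|\nabla G(z)|\le|z|^{-k}1_{\{|z|\le b\}}$ on $\mathbb R^d\setminus\{0\}$, with $d\ge2$ and $k\ge0$, then

$$|G(z)-G(z')|\le C|z-z'|\big(|z|^{-k}1_{\{|z|\le b\}}+|z'|^{-k}1_{\{|z'|\le b\}}\big). \tag{5.3}$$

To see this, join the two points by a path of comparable length outside the ball of radius $\min(|z|,|z'|)$.

Write $x_{ij}=x_i-x_j$, and set

$$X=\sum_{i<j<l}\varrho_{ijl}^{-2}\,1_{\{\varrho_{ijl}\le5b\}}.$$

Every odd field satisfying (5.2) obeys

$$\Big|\sum_{i,j,l\text{ distinct}}F(x_{ij})\cdot F(x_{il})\Big|\le C\gamma^2X. \tag{5.4}$$

Indeed, let $x_{ij}$ be the shortest side of a triangle. Its contribution is twice

$$F(x_{ij})\cdot\big(F(x_{il})-F(x_{jl})\big)+F(x_{li})\cdot F(x_{lj}).$$

The other two sides are comparable to $\varrho_{ijl}$. By (5.2) and (5.3), the contribution is $O(\gamma^2\varrho_{ijl}^{-2})$, and it vanishes if $\varrho_{ijl}>4b$.

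Let $J=\prod_{i<j}f(x_{ij})$. For $\psi=J\varphi\in H^1$, put $T=T[\psi]=\int J^2|\nabla\varphi|^2$. The ground-state substitution, (5.4), and the bound $\sum_{i<j}v_b(x_{ij})\le\frac12N^2\|\mu_b\|_2^2$ give

$$h_\varepsilon[\psi]\ge\tfrac12T-\big\langle\pi\gamma N^2\|\mu_b\|_2^2+C\gamma^2X+o_\varepsilon(1)\big\rangle_\psi. \tag{5.5}$$

### 5.2. Weighted Hardy inequalities

The cancellation in (5.4) and the vector-field method below are adapted from the many-particle Hardy inequalities of [HHLT]. The additional point is to control the weight $J^2$ uniformly in $N$ and $\varepsilon$.

**Lemma 5.1.** *There is $c_0>0$ with the following property. Suppose that, on $\operatorname{supp}\psi$, each disc of radius $b$ contains at most $n$ particles, and that $\gamma n\le c_0$. Then*

$$\langle X\rangle_\psi\le Cn^2T+CnN^2\langle\|\mu_b\|_2^2\rangle_\psi, \tag{5.6}$$

$$h_\varepsilon[\psi]\ge\big(\tfrac12-C\gamma^2n^2\big)T-\big\langle(\pi+C\gamma n)\gamma N^2\|\mu_b\|_2^2+o_\varepsilon(1)\big\rangle_\psi, \tag{5.7}$$

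*and the coefficient of $T$ in (5.7) is at least $1/4$.*

*Suppose also that at most $n_1$ particles lie within $2b$ of $x_1$. Then $Z=\sum_{j\ge2}|x_{j1}|^{-1}1_{\{|x_{j1}|\le2b\}}$ satisfies*

$$\langle Z\rangle_\psi\le Cn_1b^{-1}\|\psi\|^2+C\sqrt{n_1T}\,\|\psi\|. \tag{5.8}$$

*Proof.* For a vector field $\mathbf A=(A_1,\dots,A_N)$, integration by parts gives

$$\Big\langle\operatorname{div}\mathbf A+2\sum_{i<j}(A_i-A_j)\cdot F(x_{ij})\Big\rangle_\psi\le2\sqrt{\langle|\mathbf A|^2\rangle_\psi\,T}. \tag{5.9}$$

Take $\mathbf A=\sum_{i<j<l}\chi(\varrho_{ijl}/b)\nabla\log\varrho_{ijl}$, with a smooth cutoff $\chi$ equal to $1$ on $[0,4]$ and to $0$ on $[5,\infty)$. Hardy's inequality in $\mathbb R^4$ shows that all terms in (5.9) are finite.

Tiling the plane by squares of side $b$, we see that there are at most $CN^2b^2\|\mu_b\|_2^2$ pairs at distance at most $5b$. Each belongs to at most $Cn$ triples with $\varrho\le5b$. Since $\Delta\log\varrho=6\varrho^{-2}$, this and Cauchy–Schwarz give

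$$\operatorname{div}\mathbf A\ge6X-CnN^2\|\mu_b\|_2^2,\qquad|\mathbf A|^2\le Cn^2X.$$

Let $X_i$ be the part of $X$ coming from triples that contain $i$. Then

$$|A_i-A_j|\le C|x_{ij}|(X_i+X_j).$$

For a triple containing both indices, this follows from $(\nabla_i-\nabla_j)\log\varrho=3x_{ij}/\varrho^2$. The remaining triples are paired by exchanging $i$ and $j$, and we apply (5.3) in $\mathbb R^4$ with $k=2$. The sum over pairs in (5.9) is thus at most $C\gamma nX$ in absolute value. For small $c_0$ this proves (5.6), and (5.7) follows from (5.5).

For (5.8), take $A_1=0$ and $A_j=\chi(4|x_{j1}|/b)\,x_{j1}/|x_{j1}|$. Then $\operatorname{div}\mathbf A\ge Z-Cn_1/b$ and $|\mathbf A|^2\le n_1$. Pairs containing $1$ contribute $O(\gamma Z)$ to (5.9). The other pairs contribute $O(\gamma nZ)$, by (5.3) with $k=1$. ∎

### 5.3. Proof of Lemma 3.2

Choose $b$ so small that $\gamma N\le c_0$, and take $n=N$. The support condition is then empty. By Lemma 5.1, $T$ and $\langle X\rangle_\psi$ are bounded by the squared form norm of $h_\varepsilon$, uniformly in $\varepsilon$. Fatou's lemma proves assertion 1.

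By symmetry, $|\nabla_iS-\nabla_jS|\le C_S|x_{ij}|$. Hence $\nabla S\cdot\nabla\log J$ is bounded uniformly in $\varepsilon$. The identity

$$\nabla S\cdot\nabla\psi=J\,\nabla S\cdot\nabla\varphi+(\nabla S\cdot\nabla\log J)\psi$$

shows that $(1+|x|)^{-1}\nabla S\cdot\nabla\psi_\varepsilon$ is bounded in $L^2$ along recovery sequences. It converges weakly to the corresponding derivative of $\psi$, which proves the boundedness claim.

For compactly supported $\psi$, use a recovery sequence with fixed compact support. The gauge identity for $h_\varepsilon$ then gives the asserted formula with "$\le$". Applying this to $e^{iS}\psi$ and $-S$ gives equality. Compactly supported functions are dense in $\mathcal Q$ by Lemma 3.1. ∎

## 6. The mean-field bound and the contact

### 6.1. A lower bound in terms of the empirical measure

Given $b$ and $\delta$, associate with each configuration the function

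$$u=(\mu_b+\delta^4b^{-2})^{1/2}-\delta^2b^{-1}.$$

Since $\mu_b=u^2+2\delta^2b^{-1}u$, we have

$$u^2\le\mu_b,\qquad\|\mu_b\|_2^2\le(1+\sqrt\delta)\|u\|_4^4+8\delta^{7/2}b^{-2}. \tag{6.1}$$

**Proposition 6.1.** *Let $\delta$ be sufficiently small, $b_1>0$ and $N\ge N_0(\delta,b_1)$. For $b\le b_1$ and $|\alpha|\le1/2$, the following holds on $\{\ell_\delta\ge2b\}$, with $C$ depending only on $\omega$:*

$$h-\alpha\kappa N\mathcal C\ \ge\ \frac N2\Big[(1-C\sqrt\delta)\|\nabla u\|_2^2-\frac{1+C\sqrt\delta}{(1-\alpha)C_{\rm GN}}\|u\|_4^4-\frac{C\delta^3}{b^2}\Big].$$

It is essential that the supercritical values $\alpha>0$ are allowed.

*Proof.* Take $\theta=\theta_N+\alpha\kappa N$ and a recovery sequence supported in $\{\ell_\delta>b\}$. By (1.2) and (5.1),

$$2\pi\gamma N\le\frac{1+\delta}{(1-\alpha)C_{\rm GN}}.$$

So Lemma 5.1 applies with $n=\delta N$. It remains to bound $T$ from below, and for this we rescale to $b=1$.

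**Step 1.** Let $\mathbf a=(a(x_1),\dots,a(x_N))$, where $a$ is $M$-Lipschitz and may depend on the configuration. We claim that

$$2|\mathbf a\cdot\nabla\log J|\le\sqrt\delta\,|\mathbf a|^2+C\delta^{-1/2}\gamma^2X+C_{\delta,M}\sqrt N. \tag{6.2}$$

Split $F=F^<+F^>$ by a smooth radial cutoff at the radius $r=N^{-1/4}$. The field $F^>$ satisfies (5.2) and $|F^>|\le C\gamma/r$. By (5.4),

$$\sum_i\Big|\sum_jF^>(x_{ij})\Big|^2\le C\gamma^2X+C\sqrt N,$$

and Cauchy–Schwarz bounds its contribution.

The contribution of $F^<$ to $\mathbf a\cdot\nabla\log J$ is $\sum_{i<j}(a(x_i)-a(x_j))\cdot F^<(x_{ij})$. Let $n_c$ be the occupation numbers of a grid of side $r$. This contribution is bounded by $CM\gamma\sum n_c^2$, and

$$\sum n_c^2\le\Big(N\sum n_c^3\Big)^{1/2}\le C\big(N^2+Nr^2X\big)^{1/2}.$$

It is therefore at most $\gamma^2X+C_M\sqrt N$. This proves (6.2).

**Step 2.** Expanding a square gives

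$$0\le\int J^2|\nabla\varphi-\mathbf a\varphi|^2=T+\big\langle\operatorname{div}\mathbf a+|\mathbf a|^2+2\,\mathbf a\cdot\nabla\log J\big\rangle_\psi. \tag{6.3}$$

Choose $a=\omega*\tilde a$, where $\tilde a=\frac12\nabla\log(\mu_1+\delta^4)$. Then $M\le C_\delta$, and the derivative of $\tilde a$ with respect to one particle is $O_\delta(1/N)$. Hence

$$\operatorname{div}\mathbf a=N\int\mu_1\operatorname{div}\tilde a+O_\delta(1)=-2N\|\nabla u\|_2^2+O_\delta(1).$$

By Jensen's inequality, $|\mathbf a|^2\le N\int\mu_1|\tilde a|^2\le N\|\nabla u\|_2^2$. Combining (6.2), (6.3) and (5.6), we obtain

$$T\ge\big\langle(1-C\sqrt\delta)N\|\nabla u\|_2^2-C\sqrt\delta\,N\|\mu_1\|_2^2-C_\delta\sqrt N\big\rangle_\psi.$$

Insert this into (5.7), use (6.1), and let $\varepsilon\to0$. ∎

### 6.2. Proof of Proposition 2.5

Fix a small value of $|\alpha|>0$. Take $b$ small and $\delta=C_Kb^2$, with $C_K$ large. For small $\eta$, we have $\ell_\delta\ge2b$ on the set in question.

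As $\eta\to0$, after a translation, $\mu_b$ and its gradient approach those of $\omega_b*\rho_{r,0}$ uniformly. Let first $\eta\to0$ and then $b\to0$. Fatou's lemma and $u^2\le\mu_b$ give, uniformly in $r\in[1/K,K]$,

$$\|\nabla u\|_2^2\ge r^{-2}-o(1),\qquad\|u\|_4^4\le C_{\rm GN}r^{-2}+o(1).$$

For suitable $b$ and $\eta$, Proposition 6.1 therefore yields, for both signs of $\alpha$,

$$h-\alpha\kappa N\mathcal C\ge-\frac N{2r^2}\,\frac\alpha{1-\alpha}-N\alpha^2.$$

Divide by $|\alpha|\kappa N$, and use $h\le\mathcal E$ and $\mathfrak e=1/(2\kappa)$. We get

$$\pm(\mathcal C-\mathfrak er^{-2})\le C_K|\alpha|+\frac{\mathcal E}{|\alpha|\kappa N}.$$

Choose $|\alpha|$ small and then $N$ large. ∎

### 6.3. Configurations away from the solitons

Fix a sufficiently small $\delta_0$, and write $\ell=\ell_{\delta_0}$.

**Lemma 6.2.** *For large $N$, the following hold.*

1. *$\ell^{-2}\le C(1+\mathcal E)$.*
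2. *There is $K_0$ such that $\mathcal E\ge\mathfrak e/4$ on $\{\ell\ge K_0\}$.*
3. *For all $K,\eta>0$ there is $c>0$ such that, for $|s|\le K$,*
$$h-s\,\mathcal C\ge cN\qquad\text{on }\{1/K\le\ell\le K,\ \mathsf d(\mu,\mathcal M)\ge\eta\}.$$

*Proof.* We use a partition subordinate to the cells $\{2b\le\ell_\delta\le8b\}$, with $b$ dyadic. Its error is at most $C_\delta/(N\ell_\delta^2)$. This is integrable by Lemma 3.2(1). Lemma 3.1 therefore extends to this partition: merge all cells below a given scale and let that scale tend to zero.

On a cell, $\|\mu_b\|_2^2\ge c\delta^2b^{-2}$. For small $\delta$, (6.1) then gives

$$C_{\rm GN}\|\nabla u\|_2^2\ge\|u\|_4^4\ge c\delta^2b^{-2}. \tag{6.4}$$

**(1)** Take $\delta=\delta_0$ and $\alpha=-1/2$, and merge the cells with $b\ge1$. By Proposition 6.1 and (6.4), the form $h+\frac12\kappa N\mathcal C$ is at least $cNb^{-2}$ on each small cell. It is at least $-CN$ on the merged cell. The localization error is absorbed, so

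$$h+\tfrac12\kappa N\mathcal C\ge cN\ell^{-2}-CN.$$

Finally, $\mathcal C\le\mathcal E+C$ by (3.2) with $s=1$.

**(2)** Take $\alpha=1/2$ and $b=K_0/2$. Since $\|u\|_4^4\le Cb^{-2}$, Proposition 6.1 gives $\mathcal C\le CK_0^{-2}+C\mathcal E/N$ on this set. By (3.2) with $s=-1$, we also have $\mathcal E+\mathcal C\ge\mathfrak e/2$. Choose $K_0$ large.

**(3)** We claim that there is $c_1>0$ such that, for all sufficiently small $\delta$,

$$\|u\|_4^4\le(1-c_1)C_{\rm GN}\|\nabla u\|_2^2$$

on the intersection of the given set with any cell.

Otherwise there are configurations, with $\delta\to0$, along which the ratio $\|u\|_4^4/\|\nabla u\|_2^2$ tends to $C_{\rm GN}$. Put $r=1/\|\nabla u\|_2$. By Section 3.3, after translation and rescaling by $r$, the function $u^2$ converges to $\rho$ in $L^1$. So does $\mu_b$, since it dominates $u^2$ and has mass one.

The bound $\mu_b\le C\delta b^{-2}$ then forces $b/r\to0$. Thus the rescaled $\mu$ converges weakly to $\rho$, and $r$ is comparable to $\ell\in[1/K,K]$. It follows that $\mathsf d(\mu,\mathcal M)\to0$, a contradiction.

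Now fix $\delta\le\delta_0$ much smaller than $c_1^2$, and take $\alpha=s/(\kappa N)$. Proposition 6.1 and (6.4) give the lower bound $cNb^{-2}$ on each cell. This absorbs the localization error, and $b\le K$. ∎

## 7. Structure of low-energy states

In this section we prove Theorem 2.4. The main difficulty is that weak convergence of $\mu$ allows a thin halo of particles with a macroscopic second moment. We exclude it by a binding estimate for a single particle.

### 7.1. Weak convergence

**Lemma 7.1.** *If $\psi_N$ is normalized and $\mathcal E[\psi_N]\to0$, then $\inf_p\mathsf d(\mu,\rho_{1,p})\to0$ in probability.*

*Proof.* Fix $K\ge2K_0$. If $1/K\le\ell\le K$ and $\mathsf d(\mu,\rho_{r,p})$ is small enough, then $r$ lies in a compact interval depending on $K$. Take a sufficiently fine finite net $(r_k)$ in that interval, and a collective partition subordinate to the sets

$$\{\ell\le2/K\},\quad\{\ell\ge K/2\},\quad\{1/K\le\ell\le K,\ \mathsf d(\mu,\mathcal M)\ge\eta\},\quad\{\inf\nolimits_p\mathsf d(\mu,\rho_{r_k,p})\le3\eta\}.$$

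The excitation energies of the pieces are nonnegative, and their sum is $o(1)$. By Lemma 6.2, the first set has probability $O(K^{-2})$, and the next two pieces have norm $o(1)$.

On the $k$-th remaining piece, apply Proposition 2.5 and (3.2) with $s=-2\log r_k$. For large $N$ this gives

$$\mathcal E\ge\mathfrak e\big(1-r_k^{-2}(1+2\log r_k)\big)-o_\eta(1).$$

The bracket is positive unless $r_k=1$. Let $N\to\infty$, then $\eta\to0$, then $K\to\infty$. ∎

### 7.2. Strict binding

**Lemma 7.2.** *There is $c>0$ such that $E_{N-1}^{\theta_N}\ge-\mathfrak e+c$ for large $N$.*

*Proof.* Ratios of ground-state energies do not depend on $\theta$. It thus suffices to prove $E_{N+1}^{\theta_N}\le-\mathfrak e-c$.

Choose a normalized $\psi$ with $\|(H_N^{\theta_N}+\mathfrak e)\psi\|\le1/N$. Resolvent convergence provides $\psi_\varepsilon\to\psi$ with $H_{N,\varepsilon}^{\theta_N}\psi_\varepsilon\to H_N^{\theta_N}\psi$. Let $G_\lambda$ be the Green function of $-\Delta+\lambda^2$, and put

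$$k=G_\lambda*v_\varepsilon,\qquad M=k*v_\varepsilon,\qquad g(x,y)=\sum_jk(y-x_j).$$

We have $\int g^2dy\le N^2/(4\pi\lambda^2)$.

Evaluate $H^{\theta_N}_{N+1,\varepsilon}+\mathfrak e$ in the state $\psi_\varepsilon(x)g(x,y)$. By the IMS identity, the result is $O_\lambda(N)+\langle I\rangle_{\psi_\varepsilon}$ for small $\varepsilon$, where

$$I=\frac12\int|\nabla_yg|^2dy+\frac N2\|\nabla k\|_2^2-\beta_\varepsilon^2\sum_j\int v_\varepsilon(y-x_j)\,g^2\,dy.$$

Write $k_j=k(\cdot-x_j)$. We use three facts:

- $\int\nabla k_j\cdot\nabla k_l\le M(x_{jl})$;
- $g^2\ge k_j^2+2k_j\sum_{l\ne j}k_l$;
- $k=\beta_\varepsilon^{-2}+\theta_N/(4\pi)+O_\lambda(1)$ on $\operatorname{supp}v_\varepsilon$, so that $\beta_\varepsilon^2k\ge3/4$ there for small $\varepsilon$.

Together with Jensen's inequality, they give

$$I\le N\big(M(0)-\beta_\varepsilon^2M(0)^2\big)-\sum_{j\ne l}M(x_{jl}).$$

As $\varepsilon\to0$, the first term is $N(-\theta_N/(4\pi)+O_\lambda(1))=(C_{\rm GN}+o(1))N^2$. Also, $M\to G_\lambda$ away from the origin.

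Fix $\lambda$ so small that $\iint G_\lambda(y-y')\rho(y)\rho(y')\,dy\,dy'\ge C_{\rm GN}+2$. By Fatou's lemma and Lemma 7.1, the trial energy is at most $-N^2$ for large $N$ and small $\varepsilon$. Hence $E_{N+1}^{\theta_N}+\mathfrak e\le-4\pi\lambda^2$. ∎

### 7.3. The cost of an outlying particle

**Lemma 7.3.** *Fix $b\in(0,1]$. There are $c,\vartheta>0$ such that, for large $N$,*

$$\mathcal E\ge c\qquad\text{on }\big\{\ell\ge2b,\ \mu(\{y:|y-x_1|<3b\})\le\vartheta\big\}.$$

*Proof.* We work with an element $\psi$ of a recovery sequence. Lemma 5.1 applies with $n=\delta_0N$ and $n_1=\vartheta N$. Constants may depend on $b$.

**Step 1.** For a small $t>0$, put

$$\sigma_j=\frac{\sigma(x_{1j})}N,\qquad y_j=\sqrt{\sigma_j+t^2}-t,\qquad Y=t+\sum_{j\ge2}y_j,\qquad\Omega=\frac{|\nabla Y|^2}{Y^2}.$$

The gradient in $\Omega$ is taken in all $N$ variables. Away from collisions, $\Delta\sigma=2\pi v_b$. Since $y_j+t\le Y$, we have on $\operatorname{supp}\psi$

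$$\Delta_1Y\le\frac{C\vartheta}t-\frac1Y\sum_{j\ge2}|\nabla_jY|^2,\qquad\text{hence}\qquad-\frac{\Delta_1\sqrt Y}{\sqrt Y}\ge\frac\Omega4-\frac{C\vartheta}{t^2}.$$

Points have zero capacity in the plane. The ground-state substitution therefore gives, for $\phi\in H^1$ supported in $\operatorname{supp}\psi$,

$$\int|\nabla_1\phi|^2dx_1\ge\int\Big(\frac\Omega4-\frac{C\vartheta}{t^2}\Big)|\phi|^2dx_1. \tag{7.1}$$

Let $\Theta$ equal $0$ for $Y\le2t$ and $\pi/2$ for $Y\ge1$, and be affine in $\log Y$ in between. Set $\psi_A=\psi\cos\Theta$ and $\psi_B=\psi\sin\Theta$. The localization error is at most

$$C|\log t|^{-2}\langle\Omega1_{\{Y\le1\}}\rangle_\psi. \tag{7.2}$$

**Step 2.** On $\operatorname{supp}\psi_A$, the first particle keeps a positive distance from all the others, uniformly in $\varepsilon$. It does not interact when $\varepsilon$ is small. By (7.1),

$$h_\varepsilon[\psi_A]\ge\big\langle E_{N-1}^{\theta_N}-o_\varepsilon(1)+\tfrac18\Omega-C\vartheta t^{-2}\big\rangle_{\psi_A}. \tag{7.3}$$

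**Step 3.** On $\operatorname{supp}\psi_B$ we have $\sum\sigma_j\ge2t\sum y_j\ge2t^2$. Since $\sigma(z)\le|z|^{-1}1_{\{|z|\le b\}}$, this implies $Z\ge2t^2N$.

If $\vartheta$ is small in terms of $t$, then (5.8) gives $T[\psi_B]\ge ct^4\vartheta^{-1}N\|\psi_B\|^2$. Decreasing $\vartheta$ and using (5.7), we get $h_\varepsilon[\psi_B]\ge T[\psi_B]/8$.

Let $J_1=\prod_{j\ge2}f(x_{1j})\ge1$. On $\{Y\le1\}$ we have $\sum\sigma_j\le3$, so $J_1\le\exp(\gamma N\sum\sigma_j)\le C$. The factor $J/J_1$ does not depend on $x_1$. Apply (7.1) to $\psi_B/J$, and integrate against $(J/J_1)^2$. This yields

$$h_\varepsilon[\psi_B]\ge\big\langle c\,\Omega1_{\{Y\le1\}}-C\vartheta t^{-2}\big\rangle_{\psi_B}, \tag{7.4}$$

with $c$ independent of $t$.

Choose $t$ so that the terms with $\Omega$ in (7.3) and (7.4) absorb (7.2). Since $E_{N-1}^{\theta_N}<0$, letting $\varepsilon\to0$ gives $h\ge E_{N-1}^{\theta_N}-C\vartheta t^{-2}$. Choose $\vartheta$ small and apply Lemma 7.2. ∎

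### 7.4. Proof of Theorem 2.4

**Step 1. Second moments.** Fix $b$ such that $\ell\ge2b$ on a $\mathsf d$-neighbourhood of $\rho$. Take $\eta$ small and $r$ large. On $\{\mathsf d(\mu,\rho_{1,p})\le2\eta\}$, Lemma 7.3 then applies to every particle with $|x_i-p|\ge r$.

Localize $\psi_N$ by a collective partition to these sets, with $p\in\eta\mathbb Z^2$. Call the pieces $\psi_p$. By Lemma 7.1, the remaining piece has norm $o(1)$. Also $\sum_p\mathcal E[\psi_p]\to0$.

For $\xi>0$, put

$$g_i=(|x_i-p|-r)_+,\qquad g_0=\sqrt{\xi N},\qquad G_p=\sum_{i\ge1}g_i^2.$$

The functions $\chi_i=g_i/\sqrt{G_p+\xi N}$, $0\le i\le N$, form a partition with

$$\sum_i|\nabla\chi_i|^2\le\xi^{-1}\mu(\{|y-p|>r\}).$$

Apply Lemma 7.3 to $\chi_i\psi_p$ for each $i\ge1$. Lemma 3.1 gives

$$c\Big\langle\frac{G_p}{G_p+\xi N}\Big\rangle_{\psi_p}\le\mathcal E[\psi_p]+\xi^{-1}\big\langle\mu(\{|y-p|>r\})\big\rangle_{\psi_p}.$$

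Sum over $p$. By Lemma 7.1, the right side vanishes as $N\to\infty$ and then $r\to\infty$, for every $\xi$. Since

$$\int_{|y-p|>2r}|y-p|^2\,d\mu\le4G_p/N,$$

the tails of the second moment vanish in probability. With Lemma 7.1, this shows that $\inf_pW_2(\mu,\rho_{1,p})\to0$ in probability. The infimum is attained at $p=\bar x$.

**Step 2. Condensation.** Let $(\psi_N)$ be a droplet. By a collective localization, we may assume that it is supported in $\{\mathsf d(\mu,\rho)\le\eta_N\}$, where $\eta_N\to0$ slowly. Take $b$ small, $\delta=Cb^2$, and a symmetrized recovery sequence $\psi=J\varphi$. In this step, $o(1)$ refers to the successive limits $\varepsilon\to0$, $N\to\infty$, $b\to0$.

By (5.7), $T\le N(1+o(1))$. Use (6.3) with $a=\nabla\log Q$, for which $\int(\operatorname{div}a+|a|^2)\rho=-1$. By (6.2) and (5.6), the cross term is $o(1)N$. Thus the square in (6.3) is $o(1)N$.

Put $\phi=\psi/J_1$. By symmetry and $J_1\ge1$,

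$$\int\rho(x_1)\Big|\nabla_1\frac{\phi}{\sqrt{\rho(x_1)}}\Big|^2dx=o(1).$$

Moreover, (5.8) with $n_1=C\delta N$ gives

$$\|\psi-\phi\|^2\le\langle\log J_1\rangle_\psi\le\gamma b\,\langle Z\rangle_\psi=o(1).$$

Apply the Poincaré inequality in $x_1$ on a fixed disc. On that disc, $\psi$ is within $o(1)$ in $L^2$ of a function $\sqrt{\rho(x_1)}\,\psi'(x_2,\dots,x_N)$. The probability that $x_1$ lies outside the disc tends to the corresponding mass of $\rho$, which is arbitrarily small. Hence the occupation of $\sqrt\rho$ tends to one, and this implies convergence in trace norm. ∎

## 8. Proof of the flatness estimate

We prove Proposition 4.2. Let $\mathcal N$ consist of the $\rho_{r,p}$ with $\frac12\le r\le2$ and $|p|\le1$. Choose $d_0$ so small that, on $\{D\le2d_0\}$, two conditions hold:

- $\ell$ is bounded above and away from zero;
- every element of $\mathcal M$ within $\mathsf d$-distance $d_0$ of $\mu$ belongs to $\mathcal N$.

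For $\eta<d_0/3$, take a finite $\eta$-net $(\rho_{r_k,p_k})$ of $\mathcal N$. Take a collective partition subordinate to

$$\{D\ge d_0\},\qquad\{D\le2d_0,\ \mathsf d(\mu,\mathcal M)\ge\eta\},\qquad\{D\le2d_0,\ \mathsf d(\mu,\rho_{r_k,p_k})\le3\eta\}.$$

The form $\frac12\mathcal E\mp\mathcal B$ equals $\frac12h^{\theta_N\mp2a}$ plus a multiplication operator. Lemma 3.1 therefore applies, with error $O_\eta(1/N)$. It suffices to bound this form from below on each set.

**The first set.** By (3.2) and $\int|W|\,d\mu\le C(1+D^2)$, the form is at least $-C(1+D^2)\ge-C'D^2$.

**The second set.** By Lemma 6.2(3), the form is at least $c_\eta N-C$. This is nonnegative for large $N$.

**The remaining sets.** Write $(r,p)=(r_k,p_k)$. Proposition 2.5 gives

$$\pm a(\mathcal C-\mathfrak er^{-2})\le o_\eta(1)(1+\mathcal E). \tag{8.1}$$

An optimal coupling of $\mu$ and $\rho$ shows that, for every $\Lambda\ge1$,

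$$\int_{|y|>\Lambda}|y|^2d\mu\le4D^2+4\int_{|y|>\Lambda/2}|y|^2\rho.$$

Cut $W$ off at radius $\Lambda$ and use its uniform continuity on compact sets. Letting $\eta\to0$ and then $\Lambda\to\infty$, we obtain

$$\Big|\int W\,d(\mu-\rho_{r,p})\Big|\le CD^2+o_\eta(1). \tag{8.2}$$

Since $\rho$ is Schwartz, the second derivatives of $B$ are bounded on the parameter range of $\mathcal N$, uniformly in $\tau$. The hypothesis $\nabla B(1,0)=0$ gives

$$|B(r,p)-B(1,0)|\le C\big(m(r-1)^2+|p|^2\big)=C\,W_2(\rho_{r,p},\rho)^2\le CD^2+o_\eta(1). \tag{8.3}$$

The last step uses the weak lower semicontinuity of $W_2$ and the compactness of $\mathcal N$.

Adding (8.1)–(8.3) gives $\pm\mathcal B\le\frac12\mathcal E+CD^2+o_\eta(1)$ on these sets, with $C$ independent of $\eta$. Letting $N\to\infty$ and then $\eta\to0$ proves Proposition 4.2, and completes the proof of Theorem 2.2. ∎
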